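\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newcommand{\proof}{\noindent{\sc Proof. }}
\newcommand{\fin}{\hfill$\Box$\par\medskip}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\bf ON LARGE COMPLEMENTED SUBSPACES OF $C([0,1]^\kappa)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small {\bf Abstract.} It is shown in ZFC that, for every uncountable
cardinal $\kappa$, the space $C([0,1]^\kappa)$ has a complemented subspace
which contains $\ell_1(\kappa)$ but contains no nonseparable space $C(L)$.
No nonseparable complemented subspace of this space is isomorphic to a Banach
lattice. By contrast, a theorem of Rosenthal implies that a complemented
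subspace of $C[0,1]$ which contains $\ell_1$ is isomorphic to $C[0,1]$.}

\section{Introduction}

A closed subspace of a Banach space is {\it complemented} if it is the range
of a bounded projection. In 1960 Pe{\l}czy\'nski \cite{P1} asked whether every
complemented subspace of a space $C(K)$, $K$ compact, is isomorphic to a space
of the same form. The answer is positive for several classical spaces, among
them $c_0(\Gamma)$ and $\ell_\infty$ (see the list in \cite[\S1]{PS}). For
$C[0,1]$, Rosenthal \cite{R1} settled the case of all large subspaces: a
complemented subspace with nonseparable dual, and so in particular one which
contains $\ell_1$, is isomorphic to $C[0,1]$ itself.

For general $K$ the answer is negative. Plebanek and Salguero-Alarc\'on
\cite{PS} obtained a counterexample by building a scattered compact space in
an induction of length $2^{\aleph_0}$. De Hevia, Mart\'{\i}nez-Cervantes,
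Salguero-Alarc\'on and Tradacete \cite{HMST} then showed that this example is
not isomorphic to any Banach lattice. These developments are surveyed in
\cite{HT}.

The nonseparable counterparts of $C[0,1]$ are the spaces $C([0,1]^\kappa)$,
$\kappa$ uncountable. Pe{\l}czy\'nski \cite{P2} showed that $C([0,1]^\kappa)$
is isomorphic to $C(\{-1,1\}^\kappa)$, and Hagler \cite{H} proved that, for
regular uncountable $\kappa$, each of its closed subspaces of density $\kappa$
contains $\ell_1(\kappa)$. The example of \cite{PS} is nonseparable and does
not contain $\ell_1$, so it embeds in none of these spaces.

This leaves Pe{\l}czy\'nski's problem for the large complemented subspaces of
$C([0,1]^\kappa)$, where the theorems of Rosenthal and Hagler point to a
positive answer. Is a complemented subspace of $C([0,1]^\kappa)$ which
contains $\ell_1(\kappa)$ isomorphic to $C([0,1]^\kappa)$, or at least to some
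$C(L)$? We know of no earlier answer for any uncountable $\kappa$. We show
that the answer is negative for all of them. The counterexample is given by a
formula: it is the little H\"older space of the noise semigroup on
$\{-1,1\}^\kappa$. It contains no nonseparable $C(L)$ at all, and none of its
nonseparable complemented subspaces is isomorphic to a Banach lattice. Yet
each of its separable subspaces lies in a $1$-complemented subspace isomorphic
to $C[0,1]$.

\section{Preliminaries}

Scalars are real, compact spaces are Hausdorff, and operators are bounded and
linear. ``Contains'' means ``has a subspace isomorphic to''. For compact $L$
we identify $C(L)^*$ with the space $M(L)$ of signed Radon measures. A set
$E\subseteq L$ is {\it countably separated} if countably many members of
$C(L)$ separate the points of $E$. Thus $L$ is countably separated if and only
if it is metrizable.

The {\it kernel} of an operator $R\colon C(L)\to C(H)$ is the family of
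measures $R^*\delta_y$, $y\in H$. For $\sigma,\tau\in M(L)$ we write
$\sigma\otimes\tau$ for the Radon product. Fubini's theorem holds for Radon
products and Borel sets \cite[Ch.~7]{F}. Hence, if $\Delta$ is the diagonal of
$L\times L$,
\begin{equation}\label{diag}
(\sigma\otimes\tau)(\Delta)=\sum_{x\in L}\sigma(\{x\})\,\tau(\{x\}).
\end{equation}
Two operators $R_1,R_2\colon C(L)\to C(H)$ induce an operator
$R_1\otimes R_2\colon C(L\times L)\to C(H\times H)$, and
$(R_1\otimes R_2)^*(\lambda_1\otimes\lambda_2)
=R_1^*\lambda_1\otimes R_2^*\lambda_2$.

Throughout, $\kappa$ is an infinite cardinal and $K$ is the compact group
$\{-1,1\}^\kappa$. For $t\ge0$ let $\mu_t$ be the Radon probability on $K$
under which the coordinates are independent with mean $e^{-t}$. The
{\it noise semigroup} on $C(K)$ is given by
$$
T_tf(y)=\int f(yz)\,d\mu_t(z).
$$
(These are the convolutions by a biased coin, which Rosenthal \cite{R2}
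studied on $L_1$.) The Walsh functions $w_F(y)=\prod_{\alpha\in F}y_\alpha$,
for finite $F\subseteq\kappa$, span a dense subspace of $C(K)$, and
$T_tw_F=e^{-t|F|}w_F$. So $(T_t)$ is a strongly continuous semigroup of
contractions.

Let $\mathcal M$ be the set of finite signed Borel measures on the {\it open}
half-line $(0,\infty)$. For $\nu\in\mathcal M$ and $f\in C(K)$ put
$$
\mu_\nu(f)=\int\mu_t(f)\,d\nu(t),\qquad T_\nu f=\int T_tf\,d\nu(t).
$$
Then $\mu_\nu\in M(K)$, and $T_\nu^*\delta_y$ is the translate of $\mu_\nu$
by $y$.

\section{Construction of a counterexample from the noise semigroup}

Let $X=X_\kappa$ be the space of all $f\in C(K)$ such that
$\|T_tf-f\|_\infty=o(\sqrt t)$ as $t\to0$, with the norm
$$
\|f\|_X=\|f\|_\infty+\sup_{t>0}\frac{\|T_tf-f\|_\infty}{\sqrt t}.
$$
It is a closed subspace of the Banach space of all $f\in C(K)$ for which this
norm is finite.

\begin{theorem}\label{main}
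The space $X_\kappa$ has density $\kappa$, contains $\ell_1(\kappa)$, and is
isomorphic to a complemented subspace of $C(H)$ for every compact
$H\supseteq K$, in particular of $C([0,1]^\kappa)$. If $L$ is compact and
$X_\kappa$ contains $C(L)$, then $L$ is metrizable.
\end{theorem}

\proof Write $c_0(C(K))$ for the space of null sequences in $C(K)$. We shall
establish two properties of $X$.
\begin{quote}
(I) There are $\nu_n\in\mathcal M$ such that $Af=(T_{\nu_n}f)_{n\ge0}$ defines
an operator $A\colon X\to c_0(C(K))$ with a bounded left inverse $B$.
\end{quote}
\begin{quote}
(II) For every compact $L$ and every operator $J\colon C(L)\to X$, the set
$\{x\in L\colon\delta_x\in J^*(X^*)\}$ is countably separated.
\end{quote}

Let us first see that they imply the theorem. By (I), $X$ is isomorphic to a
complemented subspace of $c_0(C(K))$. Identify $K$ with $D\times K$, where $D$
is the Cantor set. Choose $p\in D$, pairwise disjoint clopen sets
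$U_n\subseteq D\setminus\{p\}$, and points $p_n\in U_n$ with $p_n\to p$. The
operator $(g_n)\mapsto\sum_n1_{U_n}\otimes g_n$ from $c_0(C(K))$ to
$C(D\times K)$ has the left inverse
$f\mapsto(f(p_n,\cdot)-f(p,\cdot))_n$. So $X$ is isomorphic to a complemented
subspace of $C(K)$.

If $H\supseteq K$, extend the coordinate functions of $K$ to continuous
functions $q_\alpha\colon H\to[-1,1]$. For $f\in C(K)$ and $h\in H$, let
$\tilde f(h)$ be the integral of $f$ against the product probability whose
coordinates have means $q_\alpha(h)$. Since
$\tilde w_F=\prod_{\alpha\in F}q_\alpha$, the map $f\mapsto\tilde f$ is a
contraction into $C(H)$, and restriction to $K$ is a left inverse for it.
Hence $X$ is isomorphic to a complemented subspace of $C(H)$.

On the span of the coordinate functions, $T_t$ is multiplication by $e^{-t}$.
There $\|\cdot\|_X$ is a constant multiple of the supremum norm, which is the
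$\ell_1$-norm of the coefficients. So $X$ contains $\ell_1(\kappa)$, and since
it embeds in $C(K)$ its density is $\kappa$. Finally, if
$J\colon C(L)\to X$ is an isomorphic embedding, then $J^*$ is onto, and (II)
says that $L$ is metrizable.

\medskip

We turn to (I). This is an instance of the classical representation of Besov
and real interpolation spaces as retracts of vector-valued sequence spaces
(cf.\ \cite[Ch.~6]{BL}). We give the formulas, since it matters that no
$\nu_n$ has mass at $t=0$. Put
$$
Q_{-1}=0,\qquad Q_nf=2^n\int_0^{2^{-n}}T_tf\,dt\quad(n\ge0),
$$
and define
$$
Af=\big(2^{n/2}(Q_n-Q_{n-1})f\big)_{n\ge0},\qquad
Bg=\sum_{n\ge0}2^{-n/2}(Q_n+Q_{n-1})g_n .
$$
Each $2^{n/2}(Q_n-Q_{n-1})$ equals $T_{\nu_n}$ for an absolutely continuous
$\nu_n\in\mathcal M$. For $f\in X$ and $n\ge0$,
$$
2^{n/2}\|Q_nf-f\|_\infty\le
\sup_{0<t\le2^{-n}}\frac{\|T_tf-f\|_\infty}{\sqrt t}.
$$
The right side is at most $\|f\|_X$ and tends to $0$. So $A$ is an operator
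from $X$ to $c_0(C(K))$.

The symmetric difference of $[0,2^{-n}]$ and $[t,t+2^{-n}]$ has length
$2\min(t,2^{-n})$, so $\|(T_t-I)Q_n\|\le2\min(2^nt,1)$. Therefore, for
$g\in c_0(C(K))$,
$$
\|(T_t-I)Bg\|_\infty\le4\|g\|\sum_{n\ge0}2^{-n/2}\min(2^nt,1)
\le28\sqrt t\,\|g\|.
$$
Also $\|Bg\|_\infty\le7\|g\|$. If $g$ has only finitely many non-zero terms,
then $\|(T_t-I)Bg\|_\infty=O(t)$, so $Bg\in X$. By density $B$ is an operator
from $c_0(C(K))$ to $X$. The $Q_n$ are commuting contractions which tend
strongly to $I$, so
$$
BAf=\sum_{n\ge0}(Q_n^2-Q_{n-1}^2)f=\lim_nQ_n^2f=f .
$$
This proves (I).

For (II), let $R\colon C(L)\to C(K)$ be $J$ followed by the inclusion of $X$
in $C(K)$, and let $(u_{n,y})_{y\in K}$ be the kernel of $T_{\nu_n}R$. Suppose
that $\delta_x=J^*\xi$ with $\xi\in X^*$. The functional $B^*\xi$ is a
sequence of measures $\lambda_n\in M(K)$ with $\sum_n\|\lambda_n\|<\infty$,
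and
$$
\delta_x=J^*A^*B^*\xi=\sum_n(T_{\nu_n}R)^*\lambda_n .
$$
Evaluating at $\{x\}$ by means of Lemma~\ref{kernel}(a) below, we get
$$
1=\sum_n\int u_{n,y}(\{x\})\,d\lambda_n(y).
$$
So $x$ is an atom of some $u_{n,y}$, and (II) follows from the next lemma.
\fin

\begin{lemma}\label{atoms}
Let $R\colon C(L)\to C(K)$ be an operator, let $\nu_n\in\mathcal M$ for
$n\ge0$, and let $(u_{n,y})_{y\in K}$ be the kernel of $T_{\nu_n}R$. Then
$$
E=\{x\in L\colon u_{n,y}(\{x\})\ne0\mbox{ for some }n\mbox{ and }y\}
$$
is countably separated.
\end{lemma}

\proof We use Lemmas~\ref{kernel} and~\ref{smooth}, whose proofs are
independent of what precedes them. Let $(v_y)$ be the kernel of $R$ and let
$\Delta$ be the diagonal of $L\times L$. By Lemma~\ref{kernel}(a), applied to
$R\otimes R$, the function
$$
h(y,y')=(v_y\otimes v_{y'})(\Delta)
$$
is bounded and Borel on $K\times K$.

Let $a_{n,y}\in\ell_2(L)$ be the function $x\mapsto u_{n,y}(\{x\})$. The
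measure $u_{n,y}\otimes u_{n,y'}$ is the image under $(R\otimes R)^*$ of the
translate of $\mu_{\nu_n}\otimes\mu_{\nu_n}$ by $(y,y')$. So (\ref{diag}) and
Lemma~\ref{kernel}(a) give
$$
\langle a_{n,y},a_{n,y'}\rangle=(u_{n,y}\otimes u_{n,y'})(\Delta)
=\int h(yz,y'z')\,d(\mu_{\nu_n}\otimes\mu_{\nu_n})(z,z').
$$
By Lemma~\ref{smooth} there is a countable $S\subseteq\kappa$ such that, for
each $n$, this number depends only on $y|S$ and $y'|S$. If $y|S=y'|S$, it
follows that
$$
\|a_{n,y}-a_{n,y'}\|_2^2=\langle a_{n,y},a_{n,y}\rangle
-2\langle a_{n,y},a_{n,y'}\rangle+\langle a_{n,y'},a_{n,y'}\rangle=0 .
$$
Consequently every point of $E$ is an atom of some $u_{n,y}$ with $y$ in the
compact metrizable space
$$
K_S=\{y\in K\colon y_\alpha=1\mbox{ for all }\alpha\notin S\}.
$$

Let $R_n\colon C(L)\to C(K_S)$ be $T_{\nu_n}R$ followed by restriction. Each
$R_n\otimes R_m$ has separable range. Apply Lemma~\ref{kernel}(b) to these
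countably many operators and intersect the resulting sets. We obtain a
$G_\delta$ set $W\supseteq\Delta$ such that
$$
|u_{n,y}\otimes u_{m,y'}|(W\setminus\Delta)=0
\qquad(n,m\ge0,\ y,y'\in K_S).
$$
If $x,x'$ are distinct points of $E$, then $(x,x')$ is an atom of one of these
measures, and so $(x,x')\notin W$. The complement of $W$ is $\sigma$-compact
and is covered by the open sets $\{(x,x')\colon f(x)\ne f(x')\}$,
$f\in C(L)$. Countably many of them cover it, and the corresponding functions
separate the points of $E$. \fin

The first of the two remaining lemmas holds for all kernels. Part (a) needs an
argument because a closed subset of $L$ need not be a Baire set.

\begin{lemma}\label{kernel}
Let $L$ and $H$ be compact, let $R\colon C(L)\to C(H)$ be an operator with
kernel $(v_y)$, and let $F\subseteq L$ be closed.

{\rm(a)} The function $y\mapsto v_y(F)$ is bounded and Borel, and
$(R^*\lambda)(F)=\int v_y(F)\,d\lambda(y)$ for every $\lambda\in M(H)$.

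{\rm(b)} If $R$ has separable range, there is a $G_\delta$ set $W\supseteq F$
such that $|v_y|(W\setminus F)=0$ for all $y\in H$.
\end{lemma}

\proof (a) By taking complements, it is enough to prove the same assertions
for an open set $V$ in place of $F$. Let $\mathcal F$ be the upward directed
set of all $f\in C(L)$ with $0\le f\le1$ and $\supp f\subseteq V$. The
functions
$$
y\mapsto v_y^{\pm}(V)=\sup_{f\in\mathcal F}\big(\pm Rf(y)\big)
$$
are lower semicontinuous and bounded by $\|R\|$. So $y\mapsto v_y(V)$ is
bounded and Borel.

For $f\in\mathcal F$ the function
$y\mapsto|v_y|(f)=\sup_{|g|\le f}Rg(y)$ is also lower semicontinuous, and
these functions increase along $\mathcal F$ to $y\mapsto|v_y|(V)$. Integration
against a positive Radon measure commutes with directed suprema of non-negative
lower semicontinuous functions \cite[Ch.~7]{F}. Hence
$$
\int|v_y(V)-v_y(f)|\,d|\lambda|(y)\le
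\int\big(|v_y|(V)-|v_y|(f)\big)\,d|\lambda|(y)\longrightarrow0
$$
along $\mathcal F$. By regularity $(R^*\lambda)(f)\to(R^*\lambda)(V)$. Now
pass to the limit in $(R^*\lambda)(f)=\int v_y(f)\,d\lambda(y)$.

(b) Let $\mathcal G$ be the set of $g\in C(L)$ with $\|g\|_\infty\le1$ and
$\supp g\cap F=\emptyset$. Choose $g_k\in\mathcal G$ such that the $Rg_k$ are
dense in $R(\mathcal G)$, and let $W=L\setminus\bigcup_k\supp g_k$. Then
$W\supseteq F$, and for every $y$,
$$
|v_y|(L\setminus F)=\sup_{g\in\mathcal G}Rg(y)=\sup_kRg_k(y)
\le|v_y|(L\setminus W).
$$
Thus $|v_y|(W\setminus F)=0$. \fin

The last lemma is the place where the noise is used. It is a form of
Kakutani's theorem \cite{K2} that product measures are completion regular,
with a single countable set of coordinates serving for all translates of all
the measures involved.

\begin{lemma}\label{smooth}
For every bounded Borel function $h$ on $K\times K$ there is a countable
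$S\subseteq\kappa$ such that, for all $\nu,\nu'\in\mathcal M$, the integral
$$
\int h(yz,y'z')\,d(\mu_\nu\otimes\mu_{\nu'})(z,z'),
$$
as a function of $(y,y')$, depends only on $y|S$ and $y'|S$.
\end{lemma}

\proof The functions $h$ for which the conclusion holds form a vector space
closed under bounded pointwise limits of sequences. By the monotone class
theorem we may therefore take $h=1_U$ with $U$ open. It is also enough to
consider positive $\nu$ and $\nu'$.

Write $K\times K=\{-1,1\}^\Gamma$, where $\Gamma=\kappa\times\{0,1\}$. For a
finite partial function $\sigma$ from $\Gamma$ to $\{-1,1\}$, let $[\sigma]$
be the clopen set of its total extensions. Let $\Sigma$ be the set of those
$\sigma$ for which $[\sigma]\subseteq U$.

Given a finite partial function $\rho$ and an integer $m\ge1$, consider the
$\sigma\in\Sigma$ which extend $\rho$ by exactly $m$ coordinates. Among these
choose a maximal family such that the sets $\dom\sigma\setminus\dom\rho$ are
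pairwise disjoint. If this family is finite, call it $\Sigma(\rho,m)$.
Otherwise let $\Sigma(\rho,m)$ be a countably infinite subfamily. Closing off
in $\omega$ steps, we find a countable $S\subseteq\kappa$ such that, with
$\Gamma_0=S\times\{0,1\}$,
$$
\dom\rho\subseteq\Gamma_0\ \mbox{ and }\ \sigma\in\Sigma(\rho,m)
\quad\Longrightarrow\quad\dom\sigma\subseteq\Gamma_0 .
$$
Put
$$
U_0=\bigcup\{[\sigma]\colon\sigma\in\Sigma,\ \dom\sigma\subseteq\Gamma_0\},
\qquad
N(\rho,m)=[\rho]\setminus\bigcup_{\sigma\in\Sigma(\rho,m)}[\sigma].
$$
Let $N$ be the union of the countably many sets $N(\rho,m)$ for which
$\dom\rho\subseteq\Gamma_0$ and $\Sigma(\rho,m)$ is infinite.

We claim that $U\subseteq U_0\cup N$. Let $\sigma\in\Sigma$ have exactly
$m\ge1$ coordinates outside $\Gamma_0$, and let $\rho=\sigma|\Gamma_0$. All
members of $\Sigma(\rho,m)$ have domain inside $\Gamma_0$, so $\sigma$ could
be added to this family without violating disjointness. The family is
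therefore not maximal, which means that it is infinite. Hence
$[\sigma]\subseteq[\rho]\subseteq U_0\cup N$, as claimed.

Next, $N$ is null for every translate of $\mu_\nu\otimes\mu_{\nu'}$. Suppose
that $\Sigma(\rho,m)=\{\sigma_1,\sigma_2,\dots\}$ is infinite, and let $C_k$
be the clopen set $[\rho]\setminus([\sigma_1]\cup\dots\cup[\sigma_k])$. Under
any translate of $\mu_t\otimes\mu_{t'}$, with $t,t'>0$, the coordinates are
independent and each takes either value with probability at least
$$
p(t,t')=\tfrac12\big(1-e^{-\min(t,t')}\big)>0 .
$$
By disjointness, $C_k$ has probability at most $(1-p(t,t')^m)^k$. Since
$1_{C_k}$ is continuous, the measure of $C_k$ under any translate of
$\mu_\nu\otimes\mu_{\nu'}$ is at most
$$
\iint\big(1-p(t,t')^m\big)^k\,d\nu(t)\,d\nu'(t'),
$$
which tends to $0$ as $k\to\infty$. So $N(\rho,m)=\bigcap_kC_k$ is null.

The integral in the lemma is thus unchanged when $1_U$ is replaced by
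$1_{U_0}$, and $1_{U_0}$ depends only on the coordinates in $\Gamma_0$. \fin

For $S\subseteq\kappa$ let $X(S)$ be the closed subspace of $X$ formed by the
functions which depend only on the coordinates in $S$. The next corollary
shows that the separable pieces of $X$ are isomorphic to those of
$C([0,1]^\kappa)$.

\begin{corollary}\label{local}
There are norm-one projections $P_S$ of $X$ onto $X(S)$ such that
$P_SP_{S'}=P_{S\cap S'}$. For countably infinite $S$ the spaces $X(S)$ are
isometric to one another and isomorphic to $C[0,1]$, and every separable
subspace of $X$ lies in one of them.
\end{corollary}

\proof Let $P_S$ integrate out the coordinates not in $S$ with respect to Haar
measure. It is a contraction of $C(K)$ which commutes with every $T_t$, and
this gives the first assertion. If $S$ is countably infinite, $X(S)$ is
isometric to $X_{\aleph_0}$. By Theorem~\ref{main}, this space contains
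$\ell_1$ and is isomorphic to a complemented subspace of $C[0,1]$. Its dual is
nonseparable, so it is isomorphic to $C[0,1]$ by Rosenthal's theorem. The last
assertion holds because a continuous function on $K$ depends on countably many
coordinates. \fin

Rosenthal derived his theorem from a statement about operators: an operator on
$C[0,1]$ whose adjoint has nonseparable range is an isomorphism on some copy
of $C[0,1]$. The nonseparable analogue of this fails as well.

\begin{corollary}
For $t>0$ the operator $T_t$ on $C(K)$ is an isomorphism on a copy of
$\ell_1(\kappa)$, but on no copy of a nonseparable space $C(L)$.
\end{corollary}

\proof The coordinate functions span the required copy of $\ell_1(\kappa)$. If
$R\colon C(L)\to C(K)$ is an operator and $T_tR$ is an isomorphic embedding,
then every $\delta_x$ lies in the range of $(T_tR)^*$. By
Lemma~\ref{kernel}(a), every $x\in L$ is an atom of a measure in the kernel of
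$T_tR$. Lemma~\ref{atoms}, with $\nu_n=\delta_t$, shows that $L$ is
metrizable. \fin

\section{Banach lattices and contractive projections}

Theorem~\ref{main} does not exclude that $X$ is isomorphic to a Banach
lattice, or that it is, like the example of \cite{PS}, isomorphic to the range
of a norm-one projection on some $C(L)$. We exclude both possibilities at
once. A {\it $G$-space} is a space of the form
\begin{equation}\label{gspace}
Z=\{z\in C(L)\colon z(s_i)=c_iz(t_i)\mbox{ for all }i\},
\end{equation}
where $L$ is compact and $(s_i,t_i,c_i)$ is any family in
$L\times L\times\mathbb R$.

\begin{theorem}\label{gthm}
Every $G$-space which is isomorphic to a subspace of $X$ is separable.
\end{theorem}

\proof Let $Z$ be as in (\ref{gspace}) and let $J\colon Z\to X$ be an
isomorphic embedding. For $e\in Z$ and $\varepsilon>0$ put
$L(e,\varepsilon)=\{s\in L\colon|e(s)|\ge\varepsilon\}$. The proof rests on
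the following lemma.

\begin{lemma}\label{pieces}
The restrictions of the members of $Z$ to $L(e,\varepsilon)$ form a separable
subspace of $C(L(e,\varepsilon))$.
\end{lemma}

We first deduce the theorem. Let $L_1(K)$ refer to Haar measure, and let
$j\colon Z\to L_1(K)$ be $J$ followed by the inclusions
$X\to C(K)\to L_1(K)$. The last inclusion is absolutely summing, and hence so
is $j$. Pietsch's domination theorem \cite[Theorem~2.12]{DJT} provides a
positive $\pi\in M(L)$ such that
$$
\|jz\|_1\le\int|z|\,d\pi\qquad(z\in Z).
$$

Every member of $Z$ vanishes outside the open set
$\bigcup_{e\in Z}\{e\ne0\}$. By inner regularity, this set is covered up to a
$\pi$-null set by a sequence $F_1,F_2,\dots$ of sets of the form
$L(e,\varepsilon)$. Let $F_k'=F_k\setminus\bigcup_{i<k}F_i$. Each $z\in Z$
equals $\sum_kz1_{F_k'}$ in $L_1(\pi)$, and by Lemma~\ref{pieces} each set
$\{z1_{F_k'}\colon z\in Z\}$ is separable in $L_1(\pi)$. So $Z$ is separable
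in the seminorm of $L_1(\pi)$, and therefore $j(Z)$ is separable.

A member of $L_1(K)$ has only countably many non-zero Walsh coefficients.
Hence there is a countably infinite $S\subseteq\kappa$ such that the
coefficient of $w_F$ in $Jz$ vanishes whenever $z\in Z$ and
$F\not\subseteq S$. Thus $Jz=P_SJz$ for all $z\in Z$, that is,
$J(Z)\subseteq X(S)$. Since $X(S)$ is separable by Corollary~\ref{local}, so
is $Z$.

\medskip

We now prove Lemma~\ref{pieces}. We may assume that
$L(e,\varepsilon)\ne\emptyset$. Let $V=\{e\ne0\}$, and observe that
$s_i\in V$ implies $t_i\in V$ and $c_i\neq 0$. Let $\mathcal A$ consist of the
bounded continuous functions $a$ on $V$ such that $a(s_i)=a(t_i)$ whenever
$s_i\in V$. This is a uniformly closed algebra containing the constants. We
may therefore identify it with $C(L')$ for a compact $L'$, in such a way that
evaluation at $s\in V$ becomes evaluation at a point $x(s)\in L'$.

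For $a\in\mathcal A$ the function $ea$, extended by $0$ outside $V$, is
continuous on $L$. It satisfies the relations in (\ref{gspace}): if $s_i\in V$
this follows from $a(s_i)=a(t_i)$, and otherwise both sides are $0$. So
$\Phi a=ea$ defines an operator $\Phi\colon C(L')\to Z$.

For $s\in V$, the functional $\delta_{x(s)}$ is the image under $\Phi^*$ of
$z\mapsto z(s)/e(s)$. Since $J^*$ is onto, $\delta_{x(s)}\in(J\Phi)^*(X^*)$.
By property (II) in the proof of Theorem~\ref{main}, there are
$a_1,a_2,\ldots\in\mathcal A$ which separate the points of
$\{x(s)\colon s\in V\}$. Hence, on the compact set $L(e,\varepsilon)$, every
$a\in\mathcal A$ factors continuously through the map $s\mapsto(a_k(s))_k$,
whose image is compact and metrizable. So the restrictions of the members of
$\mathcal A$ to $L(e,\varepsilon)$ form a separable space.

Finally, given $z\in Z$, let $a$ be the function $z/e$ on $V$, truncated at
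$\pm\|z\|_\infty/\varepsilon$. Then $a\in\mathcal A$, and $z=ea$ on
$L(e,\varepsilon)$. This proves the lemma, and with it the theorem. \fin

\begin{corollary}
No nonseparable complemented subspace of $X$ is isomorphic to a Banach
lattice. No nonseparable subspace of $X$ is isomorphic to the range of a
norm-one projection on a space $C(L)$.
\end{corollary}

\proof A complemented subspace of $X$ is isomorphic to a complemented subspace
of $C(K)$, and so it is an $\mathcal L_\infty$-space \cite{LR}. A Banach
lattice which is an $\mathcal L_\infty$-space is isomorphic to an AM-space
\cite[Corollary~2.2]{HMST}, and every AM-space is isometric to a $G$-space
\cite{K1}. The range of a norm-one projection on $C(L)$ is also isometric to a
$G$-space \cite{LW}. In both cases Theorem~\ref{gthm} applies. \fin

\section{Questions}

We now have two non-isomorphic nonseparable complemented subspaces of
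$C([0,1]^{\aleph_1})$, namely the whole space and $X_{\aleph_1}$. Are there
infinitely many? Other product semigroups supply candidates, since the proof
of (I) works for any strongly continuous semigroup of contractions. We also do
not know whether every nonseparable complemented subspace of
$C([0,1]^{\aleph_1})$ contains $X_{\aleph_1}$.

No attempt was made to keep the norm of the projection small. Is there, for
every $\varepsilon>0$, a projection on $C([0,1]^{\aleph_1})$ of norm at most
$1+\varepsilon$ whose range is nonseparable and contains no nonseparable
$C(L)$?

Lastly, the dual of a $G$-space is isometric to an $L_1$-space. Does
Theorem~\ref{gthm} extend to all Banach spaces with this property?

\end{document}
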